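\documentclass[12pt,aps,a4paper]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qedb}{\hfill$\square$}
\begin{document}

\title{Rigorous bounds on the dynamical critical exponent of disordered planar Ising systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relaxation time of a planar Ising ferromagnet with quenched disorder lies between $L^{2+\delta}$ and $L^{C}$, for some $\delta>0$ and with probability tending to one, whenever its interface free energy obeys hyperscaling. Hence $2<z<\infty$. The static condition is verified for the critical model with weak two-valued bond disorder, so for this model the bounds are unconditional.
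\end{abstract}

\maketitle

\section{Introduction}

This paper proves two-sided bounds on the exponent $z$ that governs the growth $\tau_L\sim L^z$ of the relaxation time of a critical Ising magnet of size $L$ with purely relaxational dynamics (model $A$). For planar magnets with quenched disorder we show that $z$ is strictly larger than the diffusive value $2$, and that it is finite, which excludes activated dynamics.

Prudnikov, Prudnikov and Krinitsyn \cite{PPK} estimated $z$ by summing four-loop series for homogeneous systems and three-loop series for disordered ones. The series for homogeneous systems have since reached five loops \cite{five}, and simulations have become very precise \cite{NB,Has,HPV}. The errors in these calculations are themselves estimates, so they do not establish even the sign of $z-2$. For disordered systems the situation is less settled. Simulations of the diluted planar model give an exponent that grows rapidly with dilution \cite{ZBP}.

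Few statements about $z$ have been proved. The classical inequality $z\ge2-\eta$ \cite{Halperin} was improved to $z\ge2$ by Masaoka, Soejima and Watanabe \cite{MSW}, who built on the method of \cite{GH}. Lubetzky and Sly \cite{LS} proved $z<\infty$ for the homogeneous planar model. To our knowledge these are the best published lower and upper bounds in two dimensions, and neither $z>2$ nor $z<\infty$ has been proved for a critical point with point disorder. A disordered sample has no exact solution, no reflection positivity and no translation invariance, and our proofs use none of these.

The upper bound follows the block recursion of \cite{LS}. The inequality of Ding, Song and Sun \cite{DSS} lets us control arbitrary boundary conditions by one static quantity. The lower bound is the main part of the paper. We construct a slow observable by revealing the spins behind a moving front. A single front gives only $z\ge2$. We distort the front at random on many scales and use hypercontractivity to show that averaging over the distortions gains a power of $L$.

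\section{Model}

Spins $\sigma_x=\pm1$ on $\mathbb Z^2$ have the weight $\exp\sum_{xy}J_{xy}\sigma_x\sigma_y$. The nearest-neighbour couplings $J_{xy}\in[0,J_*]$ include the inverse temperature. Their law is translation invariant, and sets of edges with no common endpoint carry independent couplings. This covers random bonds, bond dilution and site dilution. We write $\PP$ and $\EE$ for the disorder, and $\av{\cdot}$, $\Cov$, $\Var$ for thermal averages. The Euclidean norm is $|x|$, the maximum norm is $\|x\|$, and $\Lambda_s(y)=\{x:\|x-y\|\le s\}$, $\Lambda_s=\Lambda_s(0)$. Positive constants $c,C$ may change from line to line.

We consider the heat-bath dynamics in $\Lambda_L$, with each exterior spin fixed or removed. Its generator ${\cal L}$ has the Dirichlet form
\begin{equation}
{\cal E}(f,f')=-\av{f{\cal L}f'}=\sum_x\av{c_x\nabla_xf\,\nabla_xf'},\qquad
\nabla_xf=f|_{\sigma_x=1}-f|_{\sigma_x=-1}.
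\end{equation}
Here $c_x\in[c,1/4]$ is the product of the two conditional probabilities of $\sigma_x$ given the other spins. The relaxation time is $\tau_L=\sup_f\Var f/{\cal E}(f,f)$.

Let $A,B$ be disjoint sets in a finite Ising ferromagnet with arbitrary fields. Fixed spins count as fields. Define
\begin{equation}
K(A,B)=\frac14\ln\frac{Z_{++}Z_{--}}{Z_{+-}Z_{-+}},\qquad \Delta(A,B)=1-e^{-8K(A,B)},
\end{equation}
where $Z_{ab}$ is the partition function with $\sigma\equiv a$ on $A$ and $\sigma\equiv b$ on $B$. We need two special cases, both in zero field. The first is
\begin{equation}
\kappa(x,s)=K\big(\Lambda_s(x),\Lambda_{2s}(x)^c\big),\qquad s\ge1.
\end{equation}
The second is $K({\cal R})$, for which $A,B$ are opposite sides of a rectangle ${\cal R}$ whose other sides are free. Thus $2K({\cal R})$ is the free energy of an interface across ${\cal R}$. Our only static assumption is that this free energy stays of order one.

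\medskip\noindent\textbf{Hyperscaling condition (H).} For every $\lambda\ge1$ and $\varepsilon>0$ there is $t$ such that $\PP(1/t\le K({\cal R})\le t)\ge1-\varepsilon$ for all sufficiently large rectangles of aspect ratio at most $\lambda$ and for either pair of opposite sides.

\medskip\noindent\textbf{Theorem 1.} \emph{Under (H) there are $\delta>0$ and $C<\infty$ such that, as $L\to\infty$,}
\begin{equation}
\PP\big(L^{2+\delta}\le\tau_L\le L^C\ \text{for every boundary condition}\big)\to1.
\label{main}
\end{equation}
\emph{Condition (H), and hence (\ref{main}), holds at the critical point of the model with sufficiently weak, symmetric, independent two-valued bond disorder, including the case of no disorder.}

\medskip\noindent\textbf{Theorem 2.} \emph{In any dimension $d$, the upper bound in (\ref{main}) holds if $\sup_s\EE e^{t\kappa(0,s)}<\infty$ for some $t>0$.}

\section{Derivation of the bounds}

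\noindent\textbf{Static inequalities.}
Besides the Griffiths and FKG inequalities, we use Theorem 1.1 of \cite{DSS}. For a finite ferromagnet, a site $o$, real fields $h'$ and fields $h$ with values in $[0,\infty]$, it states that
\begin{equation}
\av{\sigma_o}_{h'+h}-\av{\sigma_o}_{h'-h}\le\av{\sigma_o}_{h}-\av{\sigma_o}_{-h}.
\label{dss}
\end{equation}

\medskip\noindent\textbf{Lemma 1.} \emph{Let $\mu$ be the Gibbs measure on a finite part of the lattice, with arbitrary fields, and let $K=K(A,B)$.}

(a) \emph{For all configurations $a$ on $A$ and $b,b'$ on $B$, the ratios $\mu(a|b)/\mu(a|b')$ and $\mu(a,b)/\mu(a)\mu(b)$ lie in $[e^{-8K},e^{8K}]$. Consequently $\osc\av{g|\sigma_A}\le\Delta(A,B)\osc g$ for functions $g$ of $\sigma_B$, where $\osc=\max-\min$. The maximal correlation of $\sigma_A$ and $\sigma_B$ is at most $\Delta(A,B)$.}

(b) \emph{If $A'$ is disjoint from $B$ and meets every path from $A$ to $B$, then $K\le K(A',B)$.}

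(c) \emph{If $A\subset\bigcup_i\Lambda_s(x_i)$ and no $\Lambda_{2s}(x_i)$ meets $B$, then $K\le\sum_i\kappa(x_i,s)$.}

\smallskip\noindent\emph{Proof.} Marginals of $\mu$ satisfy the FKG lattice condition. Hence
$$\varphi(a,b)=\ln\frac{\mu(a,b)\,\mu(-,-)}{\mu(a,-)\,\mu(-,b)}$$
increases in both arguments and lies in $[0,4K]$. The logarithm of any cross ratio $\mu(a,b)\mu(a',b')/\mu(a,b')\mu(a',b)$ therefore has modulus at most $8K$. This bounds the two ratios. In particular the joint law is a mixture containing the product law with weight $e^{-8K}$, which gives the rest of (a).

The odds of $\sigma_B\equiv+$ against $\sigma_B\equiv-$ given $\sigma_A$ are a weighted average of the same odds given $\sigma_{A'}$. The latter are extremal at $\sigma_{A'}\equiv\pm$. This gives (b).

For (c), partition $A$ into sets $A_i\subset\Lambda_s(x_i)$ and flip them from $-$ to $+$ one at a time. This writes $K$ as a sum of terms $K(A_i,B)$ in which the other pieces act as fields. Contract $A_i$ to a site $o$ and take $h=\infty$ on $B$, $h=0$ elsewhere. The effective field on $o$ is a constant plus or minus $K(A_i,B)$, and we choose $h'_o$ to cancel the constant. Then (\ref{dss}) shows that removing the fields increases $K(A_i,B)$. Thus
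\begin{equation}
K\le\sum_iK_0(A_i,B),
\label{sub}
\end{equation}
where $K_0$ is computed in zero field with the other pieces deleted. Griffiths' inequality gives $K_0(A_i,B)\le\kappa(x_i,s)$. \qedb

\medskip
Apply (\ref{sub}) to the four sides of the layer surrounding $\Lambda_{2s}$, and enlarge $\Lambda_s$ in each term. This bounds $\kappa(0,s)$ by the sum of $K({\cal R})$ over four rectangles of aspect ratio about $4$. Also $\kappa(0,s)\le Cs$ always. So (H) implies that the variables $\kappa(0,s)$, $s\ge1$, are tight. Tightness improves itself to a tail bound.

\medskip\noindent\textbf{Lemma 2.} \emph{Under (H), $\PP(\kappa(0,R)>t)\le Ce^{-ct^2}$ for all $R\ge1$.}

\smallskip\noindent\emph{Proof.} Let $k$ be large. Since $\kappa(0,R)\le CR$, we may assume $k\le R$. Put $s=R/k$ and consider the points $x\in\lfloor s\rfloor\mathbb Z^2$ with $5R/4\le\|x\|\le7R/4$. Call $x$ good if $\kappa(x,s)\le t_0$. These events have a bounded range of dependence on the grid, and their probability is close to one for large $t_0$. By the Peierls argument, with probability at least $1-e^{-k}$ every grid path across the annulus, diagonal steps allowed, contains at least $k/6$ good points.

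Label each good point by the least number of good points on a path to it from the inner boundary. Every crossing meets every label up to $k/6$, and one of these labels is carried by at most $Ck$ points. The boxes $\Lambda_s(x)$ around these points separate $\Lambda_R$ from $\Lambda_{2R}^c$. Lemma 1(b,c) gives $\PP(\kappa(0,R)>Ck)\le e^{-k}$, so $\kappa$ has exponential tails uniformly in the scale.

Now take $ck$ concentric square circuits of the grid, far enough apart to be independent. The sum of $\kappa(x,s)$ over any one of them bounds $\kappa(0,R)$. By the exponential tails and the bounded range of dependence, this sum exceeds $C'k$ with probability at most $e^{-k}$. Hence $\PP(\kappa(0,R)>C'k)\le e^{-ck^2}$. \qedb

\medskip\noindent\textbf{Verification of (H).}
In the random-cluster (FK) representation, $\tanh K({\cal R})$ is the probability that the sides $A,B$, wired separately, are connected. Without disorder it stays away from $0$ and $1$ by the crossing estimates of \cite{DHN}.

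With disorder we use the theorem of \cite{OAI}. For sufficiently weak, symmetric, independent two-valued bond disorder of fixed strength, the conditional law of the critical FK--Ising interface in a domain with one wired and one free arc converges to chordal SLE$_{16/3}$, in probability over the environment. This curve follows any given simple arc from its starting point, within any given distance, with positive probability \cite{MW}.

By Griffiths' inequality it suffices to treat rectangles of a fixed shape. Choose a square in the interior of ${\cal R}$, and wire only $A$. With $\PP$-probability tending to one, the interface has conditional probability at least $c$ of crossing a slightly longer and narrower rectangle vertically. The cluster of $A$, which borders the interface, then crosses the square vertically. Wiring $B$ as well only makes this more likely. In the same way the cluster of $B$ crosses the square horizontally with probability at least $c$. The two crossings intersect, so FKG gives $\tanh K({\cal R})\ge c^2$.

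Apply the same argument to the dual clusters of the two free sides, comparing each time with the measure in which the other three sides are wired. It gives $1-\tanh K({\cal R})\ge c^2$. This proves (H).

\medskip\noindent\textbf{The upper bound.}
By Lemma 2 it suffices to prove Theorem 2. Let $\tau({\cal R})$ be the largest relaxation time of a rectangular box over all boundary conditions. Let its longest side be $a\in[2^k,2^{k+1})$, with $k$ large. Let ${\cal R}_1,{\cal R}_2$ be its first and last two thirds along this side, and let $K=K({\cal R}\setminus{\cal R}_2,{\cal R}\setminus{\cal R}_1)$. The maximal correlation bound of Lemma 1(a) gives
$$
\Var f\le e^{8K}\sum_{i=1,2}\av{\Var(f|\sigma_{{\cal R}\setminus{\cal R}_i})},\qquad\text{so}\qquad
\tau({\cal R})\le2e^{8K}\max_i\tau({\cal R}_i).
$$
Take any $x\in{\cal R}$. The cross-sections at $0.4a$ and $0.6a$ both separate the two outer thirds, and one of them is at distance at least $0.1a-1$ from $x$. With $s=2^{k-6}$, Lemma 1(b,c) yields
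$$
K\le X_k(x):=\sum_{y\in s\mathbb Z^d,\ 5s\le\|y-x\|\le130s}\kappa(y,s).
$$
Iterate down to a box of bounded size, whose relaxation time is bounded, and choose $x$ in this last box. Each $k$ occurs a bounded number of times. Therefore
$$
\tau_L\le L^C\max_{x\in\Lambda_L}\exp\Big(C\sum_{k\le\log_23L}X_k(x)\Big).
$$
The variables $X_k(x)$ have a uniformly bounded exponential moment. They are jointly independent for $k$ in one residue class modulo $7$, since they then involve disjoint annuli around $x$. By the H\"older and Chebyshev inequalities, their sum exceeds $C'\ln L$ with probability at most $L^{-d-1}$. A union bound over $x$ proves Theorem 2.

\medskip\noindent\textbf{Screening by a half-plane.}
From now on $d=2$ and (H) holds. We write $\Delta(y;r,R|\sigma_S)$ for $\Delta(\Lambda_r(y),\Lambda_R(y)^c)$ when the spins of $S$ in the annulus between these sets are fixed. It depends only on the couplings and the fixed spins of this annulus. We first express such quantities through covariances.

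\medskip\noindent\textbf{Lemma 3.} \emph{Let $A=\Lambda_s(y)$ and $B=\Lambda_{2u}(y')^c$, with $\Lambda_{2s+1}(y)\subset\Lambda_{u-1}(y')$. Fix the spins of a set $S$ disjoint from $A\cup B$. There are functions $m,g$, bounded by $1$ and increasing in the unfixed spins, such that}
\begin{equation}
\Delta(A,B|\sigma_S)\le4e^{8\kappa(y,s)+8\kappa(y',u)}\Cov(m,g|\sigma_S).
\end{equation}
\emph{The function $m$ involves only spins, fixed or not, in $\Lambda_{2s+1}(y)$, and $g$ only spins outside $\Lambda_{u-1}(y')$.}

\smallskip\noindent\emph{Proof.} Let $m^\pm$ be the probability of $\sigma_A\equiv\pm$ given $\sigma_S$ and the spins outside $\Lambda_{2s}(y)$, divided by its maximum over the unfixed spins. Define $g^\pm$ likewise for $B$, given $\sigma_S$ and the spins in $\Lambda_u(y')$. By Lemma 1, $m^\pm\ge e^{-8\kappa(y,s)}$ and $g^\pm\ge e^{-8\kappa(y',u)}$. Put $m=m^+-m^-$ and $g=g^+-g^-$.

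All averages below are conditional on $\sigma_S$. For $a,b=\pm$, the Markov property gives
$$
\varrho_{ab}:=\frac{\mu(\sigma_A\equiv a,\ \sigma_B\equiv b)}{\mu(\sigma_A\equiv a)\,\mu(\sigma_B\equiv b)}=1+\frac{\Cov(m^a,g^b)}{\av{m^a}\av{g^b}}.
$$
By FKG this covariance has the sign $ab$. Hence
$$X:=\sum_{a,b}|\varrho_{ab}-1|\le e^{8\kappa(y,s)+8\kappa(y',u)}\Cov(m,g).$$
If $X\le1/2$, then $\Delta\le8K=2\sum|\ln\varrho_{ab}|\le4X$. Otherwise $\Delta\le1\le2X$. \qedb

\medskip
For a unit vector $v$, define
\begin{equation}
e(y;r,R,v)=\max\ \av{\Delta(y;2r,R/2|\sigma_S)}.
\end{equation}
The average is taken in the annulus $\Lambda_R(y)\setminus\Lambda_r(y)$. The maximum is over all values of its boundary spins and all sets $S$ containing $\{x\in\Lambda_R(y):(x-y)\cdot v\le-r\}$.

\medskip\noindent\textbf{Lemma 4.} \emph{Let $E(n)$ be the supremum of $\EE e(0;r,nr,v)$ over $v$ and integers $r\ge1$. Then $E(n)\le n^{-1+o(1)}$.}

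\smallskip\noindent\emph{Proof.} Fix a large $n_1$. Let $Q$ denote deterministic factors of the form $\exp[C(\ln n_1)^{2/3}]=n_1^{o(1)}$. Let $n_0\le n\le n_1$, where $n_0$ is a large constant, and let $R=nr$. In this proof $\av{\cdot}$ refers to the free measure in $\Lambda_{2R}$.

\emph{Step 1.} Take $y\in\Lambda_{R/100}$ and $T=\{x\in\Lambda_{R/32}:x\cdot v\le t\}$, where $20r\le y\cdot v-t\le22r$. Let $m_y,g$ be the functions of Lemma 3 for $A=\Lambda_{5r}(y)$, $B=\Lambda_{R/8}^c$ and $S=T$. The set $T$ misses their supports. So they do not involve $T$ or $\sigma_T$, and $g$ does not depend on $y$. We claim that, outside an event of $\PP$-probability $n_1^{-10}$,
\begin{equation}
e(y;r,R,v)\le Q\av{\Cov(m_y,g|\sigma_T)}.
\label{red}
\end{equation}
By Lemma 2 we may assume that the six variables $\kappa$ used below are at most $(\ln n_1)^{2/3}$.

Take a set $S$ and boundary spins as in the definition of $e$. We may restrict $S$ to $\Lambda_{R/2}(y)\setminus\Lambda_{2r}(y)$, and then $T\subset S$. By Lemma 1, the law of $\sigma_S$ has density at most $Q$ with respect to its law under $\av{\cdot}$. Lemma 3 gives
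$$\Delta(y;2r,R/2|\sigma_S)\le Q\Cov(m',g'|\sigma_S),$$
with $m'$ supported in $\Lambda_{5r}(y)$ and $g'$ outside $\Lambda_{R/5}(y)$.

Let $S'$ be the union of $T$ and the parts of $S$ in these two regions. Given $\sigma_{S'}$, the functions $\av{m'|\sigma_S}$ and $\av{g'|\sigma_S}$ increase with the remaining spins of $S$, so they are positively correlated. The law of total covariance and Lemma 1(a) give
$$
\av{\Cov(m',g'|\sigma_S)\,|\,\sigma_{S'}}\le\Cov(m',g'|\sigma_{S'})\le\Delta(y;5r,R/5|\sigma_T).
$$
By Lemmas 1(b) and 3, the last quantity is at most $Q\Cov(m_y,g|\sigma_T)$. This proves (\ref{red}).

\emph{Step 2.} Let $t_i=100ri$ with $|t_i|\le R/400$, and let $T_i$ be the corresponding sets. Let $W_i$ consist of the points $y\in r\mathbb Z^2\cap\Lambda_{R/100}$ with $20r\le y\cdot v-t_i\le22r$. There are of order $n$ indices $i$, and each $W_i$ has of order $n$ points.

For $y\in W_i$ the support of $m_y$ lies in $T_{i+1}$. Hence the variables $M_i=\sum_{y\in W_i}(m_y-\av{m_y|\sigma_{T_i}})$ are martingale differences. Since $|g|\le1$,
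\begin{equation}
\sum_i\sum_{y\in W_i}\av{\Cov(m_y,g|\sigma_{T_i})}=\Big\langle g\sum_iM_i\Big\rangle
\le\Big(\sum_i\sum_{y,y'\in W_i}\av{\Cov(m_y,m_{y'}|\sigma_{T_i})}\Big)^{1/2}.
\label{bessel}
\end{equation}

Put $j=\lfloor\|y-y'\|/66r\rfloor$, $r'=22r$ and $R'=jr'$. The boxes $\Lambda_{R'}(y)$ and $\Lambda_{R'}(y')$ are well separated and lie in $\Lambda_{R/32}$. For $j\ge n_0$, Lemma 1(a) gives
$$
\Cov(m_y,m_{y'}|\sigma_{T_i})\le\Delta(y;2r',R'/2|\sigma_{T_i})\,\Delta(y';2r',R'/2|\sigma_{T_i}).
$$
Conditioning on the spins outside the two annuli bounds the thermal average by $e(y;r',R',v)\,e(y';r',R',v)$. These two factors are independent under $\PP$. For given $y$, each value of $j$ occurs at most $C$ times.

We average (\ref{red}) and (\ref{bessel}) over the disorder and use translation invariance of its law. For any $j_0\ge n_0$ this gives
$$
nE(n)\le Q\Big(j_0+\sum_{j_0\le j\le n}E(j)^2\Big)^{1/2}+1.
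$$
Let $b=\max_{n_0\le n\le n_1}nE(n)$. Then $b\le Q(j_0+2b^2/j_0)^{1/2}+1$. Choosing $j_0=\lceil8Q^2\rceil$ gives $b\le CQ^2=n_1^{o(1)}$. \qedb

\medskip\noindent\textbf{A slow observable.}
We return to $\Lambda_L$ and put $r=L/100$. Let $m,g$ be the functions of Lemma 3 for $A=\Lambda_r$, $B=\Lambda_{32r}^c$ and $S=\emptyset$. For large $L$, $m$ is supported in $|x|\le3r$ and $g$ in $|x|\ge15r$. By Griffiths' inequality, $K(A,B)\ge K({\cal R})$ for a rectangle of fixed shape joining $A$ to $B$. Thus (H) gives
\begin{equation}
\Cov(m,g)\ge1/\ln L
\label{cov}
\end{equation}
with probability tending to one. This event, like all the disorder events below, can be chosen independently of the boundary condition.

Choose $t_0$ with $\PP(\kappa(0,s)>t_0)\le2^{-14}$ for all $s$. With probability tending to one, for every $x\in\Lambda_L$, at least half of the independent variables $\kappa(x,4^k)$ with $2\cdot4^k\le r$ are at most $t_0$. Applying Lemma 1(a) to these annuli in turn, we find $\alpha\in(0,1)$ such that
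\begin{equation}
\Cov(m,\sigma_x)\le L^{-\alpha}\qquad(5r-1\le|x|\le11r+1).
\label{arm}
\end{equation}

Let $U=\int_0^\infty e^{t{\cal L}}(m-\av m)\,dt$, so that ${\cal E}(U,f)=\Cov(m,f)$ for all $f$. The dynamics preserves monotonicity, so $\nabla_xU\ge0$. Taking $f=\sigma_x$ gives $2\av{c_x\nabla_xU}=\Cov(m,\sigma_x)$. Taking $f=U$ gives ${\cal E}(U,U)\le\tau_L$. Let $H_y=\sum_{|x-y|\le1}\nabla_xU$. Then
\begin{equation}
\av{H_y}\le CL^{-\alpha}\quad(5r\le|y|\le11r),\qquad\sum_y\av{H_y^2}\le C\tau_L.
\label{H}
\end{equation}

We now construct the trial function. Fix a large integer $N$, put $\ell_j=N^j$, and let $n$ be the largest integer with $\ell_{n+1}\le r$. For $1\le j\le n$ choose independent uniform unit vectors $a_j$ and phases $\phi_j$, and define
\begin{equation}
\Phi_j(x)=x+\tfrac12\ell_j\,a_j^\perp\sin(a_j\cdot x/\ell_j+\phi_j),\qquad
\chi_j(x)=|\Phi_n\circ\dots\circ\Phi_j(x)|.
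\end{equation}
Set $\chi=\chi_1$ and $\chi_{n+1}(x)=|x|$. The shear $\Phi_j$ moves points by at most $\ell_j/2$. Its Jacobian and the inverse Jacobian have norm at most $3/2$. So $\chi(x)$ differs from $|x|$ by at most $r/N$, and $\chi$ has Lipschitz constant $w=(3/2)^n$, which is $o(r)$.

With independent uniform $\xi_x\in[0,1]$, let
\begin{equation}
S_t=\{x:\chi(x)+w\xi_x\le t\},\qquad f=\frac1{4r}\int_{6r}^{10r}{\rm E}_{\chi,\xi}\av{g|\sigma_{S_t}}\,dt.
\end{equation}
Each $S_t$ in this integral contains the support of $m$ and misses that of $g$. Hence $\Cov(m,f)=\Cov(m,g)$.

Take one more uniform variable $u\in[0,1]$. Write $\omega=(\chi,\xi,u)$, $t_y=\chi(y)+wu$ and $S^y=S_{t_y}\setminus\{y\}$. Define
$$
D_y^\omega=\Cov(g,\sigma_y|\sigma_{S^y})\ge0\quad\text{if }6r\le t_y\le10r,
$$
and $D_y^\omega=0$ otherwise. Only sites with $5r\le|y|\le11r$ contribute.

\medskip\noindent\textbf{Lemma 5.} \emph{We have}
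\begin{equation}
\sum_y{\rm E}_\omega\av{(D_y^\omega)^2}\le1,\qquad
0\le\nabla_xf\le\frac{Cw}{L}\sum_{|y-x|\le1}{\rm E}_\omega D_y^\omega.
\label{sumrule}
\end{equation}

\noindent\emph{Proof.} Fix $\chi$ and write $F_S=\av{g|\sigma_S}$. The sites belong to $S_t$ independently. Call $y$ active if $\chi(y)<t<\chi(y)+w$. The probability that an active site belongs to $S_t$ grows at rate $1/w$. Adding $y$ to a set $S\not\ni y$ increases $\av{F_S^2}$ by
$$\av{\Var(F_{S\cup\{y\}}|\sigma_S)}\ge\av{\Cov(g,\sigma_y|\sigma_S)^2}.$$
We differentiate ${\rm E}_\xi\av{F_{S_t}^2}\in[0,1]$ in $t$, integrate, and substitute $t=t_y$ in the term of $y$. This gives the first bound.

If $x\notin S_t$, then $\nabla_xF_{S_t}=0$. If $x\in S_t$ is active, then $\nabla_xF_{S_t}\le C\Cov(g,\sigma_x|\sigma_{S_t\setminus\{x\}})$, because the conditional probabilities of $\sigma_x$ are bounded away from zero.

If $x\in S_t$ is not active, then for almost every $t$ all its neighbours $y\notin S_t$ are active. Flipping $\sigma_x$ multiplies the conditional weight by $\exp(\pm2\sum_yJ_{xy}\sigma_y)$, summed over these neighbours. Adding $C\sum_y\sigma_y$ to this factor, or to its negative, gives an increasing function. So FKG yields $\nabla_xF_{S_t}\le C\sum_y\Cov(g,\sigma_y|\sigma_{S_t})$ for either value of $\sigma_x$. Integration over $t$ gives the second bound. \qedb

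\medskip
Since $\Cov(m,g)={\cal E}(U,f)$, we obtain from (\ref{cov}) and (\ref{sumrule}) the basic inequality
\begin{equation}
\frac1{\ln L}\le\frac{Cw}{L}\sum_y\av{H_y\,{\rm E}_\omega D_y^\omega}.
\label{basic}
\end{equation}
The Cauchy--Schwarz inequality alone would give $\tau_L\ge cL^2/(w\ln L)^2$. To do better we split $D_y^\omega$ into typical and exceptionally large values. The typical values are controlled by the small mean of $H_y$. The large values rarely occur for two independent fronts at once, which we deduce from the following form of hypercontractivity (compare \cite{Rothaus}).

\medskip\noindent\textbf{Lemma 6.} \emph{Let $(Y_k,Y_k')$ be independent pairs. Suppose that each joint law has density in $[1/M,M]$ with respect to the product of its marginals. There is $\gamma=\gamma(M)\in(0,1/2)$, independent of the number of pairs, such that}
\begin{equation}
{\rm E}[F(Y)F'(Y')]\le\|F\|_2\,\|F'\|_2\,{\rm P}(F'\ne0)^\gamma.
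\end{equation}

\noindent\emph{Proof.} For one pair, let $X={\rm E}[F|Y']-{\rm E}F$ and let $s^2$ be the variance of $F$. Then $\|X\|_2\le(1-1/M)s$ and $\|X\|_\infty\le Ms$. For $p>2$, the function $t\mapsto\|{\rm E}F+tX\|_p^2$ has zero derivative at $0$ and second derivative at most $2(p-1)\|X\|_p^2$. Hence
$$
\|{\rm E}[F|Y']\|_p^2\le({\rm E}F)^2+(p-1)(1-1/M)^{4/p}M^{2-4/p}s^2\le\|F\|_2^2
$$
if $p$ is close enough to $2$. By Minkowski's inequality, this $L^2\to L^p$ contraction extends to any number of independent pairs. H\"older's inequality gives the claim with $\gamma=1/2-1/p$. \qedb

\medskip\noindent\textbf{Geometry of the fronts.}
The shear $\Phi_j$ has second derivative at most $1/2\ell_j$. The chain rule gives
$$
\frac{\|\nabla^2\chi_j\|}{|\nabla\chi_j|}(x)\le\frac{27}8\,\frac{\|\nabla^2\chi_{j+1}\|}{|\nabla\chi_{j+1}|}(\Phi_jx)+\frac3{4\ell_j}.
$$
For $N\ge14$ and $|x|\ge2r$, downward induction bounds the left side by $1/\ell_j$. Also $|\nabla\chi_j|\ge(2/3)^n$, and the shears finer than $\Phi_j$ move points by at most $\ell_{j-1}$ in total.

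Let $v_j(y)$ be the direction of $\nabla\chi_j(y)$. For $\rho\le\ell_j/10$ and $x\in\Lambda_\rho(y)$, Taylor's formula gives
$$
\chi(x)-\chi(y)=|\nabla\chi_j(y)|\,\big[(x-y)\cdot v_j(y)+O(\ell_{j-1}+\rho^2/\ell_j)\big].
$$
Inside $\Lambda_\rho(y)$, the set $S^y$ therefore agrees with the half-plane $(x-y)\cdot v_j(y)\le0$, except within distance
\begin{equation}
C(\ell_{j-1}+\rho^2/\ell_j+3^n)
\label{flat}
\end{equation}
of its edge. The front, meaning the sites of $S^y$ with a neighbour outside $S^y$, lies within the same distance of this edge. By the Markov property, $D_y^\omega$ depends only on the spins of the front.

Condition on $\Phi_{j+1},\dots,\Phi_n$ and put $V=\nabla\chi_{j+1}(y)$. Up to an angle $O(1/N)$, $v_j(y)$ is the direction of $V+\frac12(a_j^\perp\cdot V)a_j\cos\phi$, with $\phi$ uniform. The angle between this vector and $V$ has a fixed law without atoms. So for $N\ge C/\theta$, the conditional probability that $v_j(y)$ is within angle $\theta$ of a given line is at most some $\pi(\theta)$, where $\pi(\theta)\to0$ as $\theta\to0$.

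\medskip\noindent\textbf{The lower bound.}
We choose the constants in the following order, independently of $L$.

(i) Put $\varepsilon=\alpha/10$, and take $\theta<1/2$ with $2\pi(\theta)^\varepsilon\le1/16$.

(ii) Take a multiple $N_0$ of $4$, large compared with $1/\theta$, such that $E(N_0/4)+1/N_0\le N_0^{-1+\varepsilon}$. This is possible by Lemma 4. Put $\rho_k=N_0^k$, and call $O_k(y)=\{x:\rho_k<\|x-y\|<\rho_{k+1}\}$ the $k$th shell.

(iii) For $k\ge1$ let $s=\lfloor\theta\rho_k/10\rfloor$. Call the shell regular if the sum of $\kappa(x,s)$, over the $x\in s\mathbb Z^2$ with $\Lambda_s(x)$ meeting it, is at most $\frac18\ln M$. The number of terms is bounded. By tightness, we can choose $M$ so that a shell is irregular with probability at most $(4N_0^4)^{-2/\varepsilon}$. Let $\gamma=\gamma(M)$.

(iv) Take an integer $q\ge4/(\varepsilon\gamma)$, and put $N=N_0^q$. Then $w\le L^{1/q}$.

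We use the $qn$ shells $0\le k<qn$, and note that $cL\le N_0^{qn}\le L$. Regularity events are independent for indices of equal parity. With probability tending to one, every $y\in\Lambda_L$ therefore has at most $\varepsilon qn$ irregular shells.

Shell $k$ belongs to level $j$ if $\ell_{j-1}\le\rho_k<\ell_j$. Call it flat if
$$N_0\max(\ell_{j-1},3^n)\le\rho_k\le\ell_j/N_0^3.$$
At most $5n\le\varepsilon qn$ shells are not flat. By (\ref{flat}), in a flat shell the front is within $\theta\rho_k/10$ of the line through $y$ normal to $v_j(y)$, and $S^y$ contains the part of the half-plane $(x-y)\cdot v_j(y)\le-\rho_k$ in that shell. Define
$$
\bar e_y^{\,\omega}=\prod_{k\ \rm flat}\max\big\{e(y;2\rho_k,\rho_{k+1}/2,v_{j(k)}(y)),\ 1/N_0\big\},
$$
where $j(k)$ is the level of shell $k$. This quantity does not depend on the spins. For fixed $\omega$ its factors are independent under $\PP$, so (ii) gives $\EE\bar e_y^{\,\omega}\le CL^{-1+2\varepsilon}$. By Markov's inequality, with probability tending to one,
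\begin{equation}
\sum_y{\rm E}_\omega\bar e_y^{\,\omega}\le L^{1+3\varepsilon}.
\label{ebar}
\end{equation}
From here on we fix couplings for which all the high-probability events above hold.

Let $F_y^\omega=D_y^\omega$ when $D_y^\omega>L^{3\varepsilon}\bar e_y^{\,\omega}$, and $F_y^\omega=0$ otherwise. By (\ref{H}) and (\ref{ebar}), the typical values contribute
\begin{equation}
\sum_y\av{H_y\,{\rm E}_\omega(D_y^\omega-F_y^\omega)}\le CL^{-\alpha}L^{3\varepsilon}L^{1+3\varepsilon}=CL^{1-4\varepsilon}.
\label{typ}
\end{equation}

For the large values, fix $y$ and take independent copies $\omega,\omega'$. Call level $j$ parallel if the two lines at that level make an angle less than $\theta$. Call the pair exceptional if more than $\varepsilon n$ levels are parallel. Given either member of the pair, this has probability at most $2^n\pi(\theta)^{\varepsilon n}\le16^{-n}$. Since $2FF'\le F^2+F'^2$, exceptional pairs contribute at most $16^{-n}{\rm E}_\omega\av{(D_y^\omega)^2}$ to ${\rm E}_{\omega,\omega'}\av{F_y^\omega F_y^{\omega'}}$.

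Suppose the pair is not exceptional. Call a shell good if it is flat, regular and in a level that is not parallel. At most $2\varepsilon qn$ flat shells fail to be good. Let ${\cal G}$ denote all spins outside the good shells. These include the layers $\|x-y\|=\rho_k$, so the good shells are independent given ${\cal G}$.

In a good shell, let $Y_k,Y_k'$ be the spins of the two fronts. The fronts are there at distance at least $0.4\theta\rho_k$ from each other in the maximum norm. By Lemma 1(a,c) and (iii), the pairs $(Y_k,Y_k')$ satisfy the hypothesis of Lemma 6 conditionally on ${\cal G}$.

It remains to bound the probability that $F_y^{\omega'}\ne0$. Applying Lemma 1(a) to the good shells in turn gives
$$
D_y^{\omega'}\le\prod_{k\ \rm good}\Delta(y;4\rho_k,\rho_{k+1}/4|\sigma_{S^y}),
$$
where $S^y$ is the set built from $\omega'$. Given ${\cal G}$, the factors are independent, and each has mean at most the corresponding factor of $\bar e_y^{\,\omega'}$. The omitted factors of $\bar e_y^{\,\omega'}$ are at least $1/N_0$ each. Therefore
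$$\av{D_y^{\omega'}|{\cal G}}\le N_0^{2\varepsilon qn}\,\bar e_y^{\,\omega'}\le L^{2\varepsilon}\bar e_y^{\,\omega'}.$$
By Markov's inequality, $F_y^{\omega'}\ne0$ has conditional probability at most $L^{-\varepsilon}$. Lemma 6, followed by the average over ${\cal G}$, gives
$$
\av{F_y^\omega F_y^{\omega'}}\le\tfrac12L^{-\varepsilon\gamma}\av{(D_y^\omega)^2+(D_y^{\omega'})^2}.
$$
We add the exceptional pairs, sum over $y$ and use (\ref{sumrule}):
\begin{equation}
\sum_y\av{({\rm E}_\omega F_y^\omega)^2}\le L^{-\varepsilon\gamma}+16^{-n}.
\label{large}
\end{equation}

Now insert (\ref{typ}) and (\ref{large}) into (\ref{basic}), using Cauchy--Schwarz and (\ref{H}) for the large values. The result is
$$
\frac1{\ln L}\le CwL^{-4\varepsilon}+\frac{C\sqrt{\tau_L}}{L}\big(wL^{-\varepsilon\gamma/2}+w\,4^{-n}\big).
$$
By (iv), $w\le L^{\varepsilon\gamma/4}$, so the first term is negligible. Moreover $w\,4^{-n}=(3/8)^n$ with $n=\ln L/\ln N+O(1)$. For large $L$ we conclude that
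\begin{equation}
\tau_L\ge L^{2+\delta}\qquad\text{for every}\quad 0<\delta<\min\Big\{\frac{\varepsilon\gamma}2,\ \frac{2\ln(8/3)}{\ln N}\Big\}.
\end{equation}
This completes the proof of Theorem 1.

\section{Conclusion}

We have proved that one static property, an interface free energy of order one, forces $2<z<\infty$ in a planar Ising ferromagnet with quenched disorder. The statement holds for typical samples and all boundary conditions. It does not presuppose that $\ln\tau_L/\ln L$ converges. It is unconditional for weak two-valued bond disorder, where it makes the bound $z\ge2$ of \cite{MSW} strict and extends the polynomial bound of \cite{LS} to a disordered critical point.

We compare these bounds with the available estimates. For the homogeneous planar model, the series summations give $z=2.0842\pm0.0039$ \cite{PPK} and $z=2.14\pm0.02$ \cite{five}, and simulations give $z=2.1667\pm0.0005$ \cite{NB}. All of them lie above $2$, as Theorem 1 requires. Our constants $\delta$ and $C$ are not explicit, so the theorem does not decide between these values.

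For site dilution, bond dilution and strong disorder, Theorem 1 reduces the dynamical problem to condition (H), which we have not proved in those cases. Wherever (H) holds, the increase of the measured exponent with dilution \cite{ZBP} cannot signal activated scaling at a fixed concentration. We do not show that $z$ is independent of the disorder.

In three dimensions, the value $z=2.0237\pm0.0055$ of \cite{PPK} for homogeneous systems has been refined to $2.0235\pm0.0008$ \cite{five} and $2.0245\pm0.0015$ \cite{Has}. For disordered systems the value $2.1792\pm0.0004$ of \cite{PPK} disagrees with the simulation result $2.35\pm0.02$ \cite{HPV}. We do not improve these numbers. Theorem 2 shows only that $z$ is finite there under a hyperscaling hypothesis. Our proof of the lower bound is specific to the plane: in three dimensions two fronts meet along a curve, and (\ref{typ}) would require a stronger decay estimate than (\ref{arm}).

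\end{document}
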